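\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\IS}{\mathrm{IS}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\bn}{\mathbf{n}}

\title{Majorization and the Erd\H{o}s--Moser problem modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s and Moser asked how many subsets of a set of $n$ real numbers can have the same sum, and Stanley showed that a centred interval of integers is extremal. We solve the problem in $\Z_p$, for every odd prime $p$ and every $n$. The solution comes from a majorization theorem for sums of distinct elements: the distribution of the subset sums of an $n$-set is majorized by that of a centred interval, and the same holds for subsets of a fixed size. The proof compresses all the summand sets and the target set at once, along the cosets of a subgroup of prime index. It applies in every finite abelian group of odd order, to sets whose size is at most the least prime factor of the order. We also determine the least possible number of subsets of an $n$-set in $\Z_p$ with a given sum, and we obtain Pollard-type strengthenings of the theorems of Dias da Silva--Hamidoune and Balandraud.
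\end{abstract}
\maketitle

\section{Introduction}

The question of how often a single value can occur among the subset sums of a set has a long history. Erd\H{o}s and Moser \cite{Erd65} raised it for sets of $n$ real numbers. S\'ark\"ozy and Szemer\'edi \cite{SS65} found the order of magnitude $2^nn^{-3/2}$. Stanley \cite{Sta80} gave the exact answer by means of the hard Lefschetz theorem, and Proctor \cite{Pro82} recast his proof in terms of linear algebra. One extremal set is
\[
C_n\coloneqq\left\{-\left\lfloor\tfrac{n-1}{2}\right\rfloor,\dots,\left\lceil\tfrac{n-1}{2}\right\rceil\right\}.
\]
Both proofs use the ordering of the real line to turn a family of subsets with a common sum into an antichain. Modulo a prime there is no such ordering, and the sums wrap around the group. We overcome these difficulties by comparing entire distributions, in the following sense.

\begin{definition}
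For a nonnegative function $f$ on a finite set, let $T_b(f)$ be the sum of its $b$ largest values, with zeros appended if there are fewer than $b$ values. We say that $f$ is majorized by $g$, and write $f\preccurlyeq g$, if $f$ and $g$ have the same total sum and $T_b(f)\leq T_b(g)$ for all $b\geq0$.
\end{definition}

The domains of $f$ and $g$ may differ. After padding with zeros, the classical inequality of Karamata \cite{Kar32} takes the following form.

\begin{prop}[Karamata's inequality]\label{prop:karamata}
If $f\preccurlyeq g$ and $\Phi:[0,\infty)\to\mathbb{R}$ is convex with $\Phi(0)=0$, then $\sum_x\Phi(f(x))\leq\sum_y\Phi(g(y))$.
\end{prop}

Lev \cite{Lev01} deduced from Pollard's theorem \cite{Pol74} that the representation function of a sumset $A_1+\dots+A_s$ in $\Z_p$ is majorized by that of a sum of intervals. Huczynska, Rakhmonov and Yip \cite{HRY26} recently proved the analogue in $\Z_2^n$ by a different route. They compress the summands and a target set simultaneously, obtain majorization first, and only then derive a Pollard-type theorem. In both results the summands are chosen independently. We prove a majorization theorem of the same form for summands that are required to be distinct.

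For a subset $A$ of a finite abelian group $G$, let $r_{A,k}(x)$ be the number of $k$-element subsets of $A$ with sum $x$, and let $r_A\coloneqq\sum_{k\geq0} r_{A,k}$. We call $A$ \emph{asymmetric} if $A\cap(-A)=\varnothing$. For $0\leq n\leq p$, the initial segment $\IS_n$ is the image of $\{1,\dots,n\}$ in $\Z_p$. Convolution is denoted by $*$.

\begin{thm}\label{thm:main}
Let $p$ be an odd prime, and let $G$ be a finite abelian group whose order has no prime factor smaller than $p$. Let $A_1,\dots,A_s\subseteq G$ satisfy $|A_i|=n_i\leq p$, and let $0\leq k_i\leq n_i$. Let $D_1,\dots,D_t\subseteq G$ be asymmetric, with $|D_j|=m_j\leq (p-1)/2$. Define
\begin{align*}
r&\coloneqq r_{A_1,k_1}*\dots*r_{A_s,k_s}*r_{D_1}*\dots*r_{D_t}&&\text{on }G,\\
r^*&\coloneqq r_{\IS_{n_1},k_1}*\dots*r_{\IS_{n_s},k_s}*r_{\IS_{m_1}}*\dots*r_{\IS_{m_t}}&&\text{on }\Z_p.
\end{align*}
Then, for every $B\subseteq G$,
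\begin{equation}\label{eq:main}
\sum_{x\in B}r(x)\leq T_{|B|}(r^*).
\end{equation}
Consequently, $r\preccurlyeq r^*$.
\end{thm}

When $G=\Z_p$, the restrictions on the sizes hold automatically. The theorem is sharp whenever $p$ divides $|G|$, since $G$ then contains $\Z_p$. The case $G=\Z_p$, $t=0$, $k_1=\dots=k_s=1$ is Lev's majorization statement.

The compressions of \cite{HRY26} move elements within two-point cosets. We compress a linear model of each set instead. A set of $n$ points becomes an operator with a cyclic vector, and compression keeps only the part of this operator that raises degrees. What remains is a single Jordan block, which depends on $n$ alone. At the same time, the target set $B$ becomes a polynomial of degree $|B|$, and compression keeps only its leading term. The count on the left of \eqref{eq:main} is bounded by the dimension of a kernel, and this dimension cannot decrease under compression.

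Several ingredients have classical sources. Derivations on exterior powers were introduced to this subject by Dias da Silva and Hamidoune \cite{DH94}, and invariant factors were used to count representations by Caldeira and Dias da Silva \cite{CD98}. Spinors underlie the proofs of Stanley and Proctor, and the degeneration of a regular element to a principal nilpotent one goes back to Kostant \cite{Kos63}. Tensor products of Jordan blocks in characteristic $p$ are well understood; see \cite{AF78}. K\'arolyi \cite{Kar04} used induction along subgroups for restricted sumsets.

\subsection{The Erd\H{o}s--Moser problem in \texorpdfstring{$\Z_p$}{Zp}}
If the summands are allowed to coincide, the modular problem was solved by Griggs \cite{Gri93}. For distinct residues, Erd\H{o}s and Heilbronn \cite{EH64} showed that $r_A$ is asymptotically uniform on $\Z_p$ when $|A|^3/p^2\to\infty$. At the other extreme, Nguyen \cite{Ngu12} obtained asymptotic and stability results by Fourier analysis, for $p$ large in terms of $|A|$. Upper bounds for $r_{A,k}$ are a key input to the recent work on Graham's rearrangement conjecture \cite{PS26,NTV26}. To the best of our knowledge, the exact problem in $\Z_p$ has remained open, apart from the range of very large $p$ in which it reduces to Stanley's theorem. The following result solves it.

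\begin{thm}\label{thm:EM}
Let $p$ and $G$ be as in Theorem~\ref{thm:main}, and let $A\subseteq G$ have size $n$, where $1\leq n\leq p$. Regard $C_n$ as a subset of $\Z_p$. Then the following hold.
\begin{enumerate}[label=\arabic*)]
\item We have $r_A\preccurlyeq r_{C_n}$, and $r_{A,k}\preccurlyeq r_{C_n,k}$ for every $0\leq k\leq n$.
\item If $0\notin A$ and $n<p$, then $r_A\preccurlyeq r_{C_{n+1}\setminus\{0\}}$.
\item If $A$ is asymmetric and $n<p/2$, then $r_A\preccurlyeq r_{\IS_n}$.
\end{enumerate}
\end{thm}

Thus no $n$-set in $\Z_p$ has more subsets with a common sum than $C_n$. Majorization also controls the least popular sum, and both extremal values are given in Theorem~\ref{thm:values}. Letting $p\to\infty$ recovers Stanley's theorem for sets of integers.

\subsection{Sumset estimates}
The theorem of Dias da Silva and Hamidoune \cite{DH94} states that the $k$-element subsets of an $n$-set in $\Z_p$ have at least $\min\{p,k(n-k)+1\}$ different sums. It was extended to finite abelian groups by K\'arolyi \cite{Kar04} for $k=2$, and by Du and Pan \cite{DP24} for all $k$. Balandraud \cite{Bal12} proved that an asymmetric $m$-set in $\Z_p$ has at least $\min\{p,1+m(m+1)/2\}$ subset sums. Caldeira and Dias da Silva \cite{CD98} obtained a version of the first result with multiplicities, in the style of Pollard, for $k=2$. Theorem~\ref{thm:pollard} gives the sharp version with multiplicities for every $k$, and also for Balandraud's theorem.

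\subsection{Organization of the paper}
Section~\ref{sec:prelim} introduces the linear models and computes their invariants. Section~\ref{sec:compression} describes the compression and proves Theorem~\ref{thm:main}. In Section~\ref{sec:app} we deduce Theorem~\ref{thm:EM}, the Pollard-type inequality, and a monotonicity property of $r^*$. The extremal values are determined in Section~\ref{sec:extremal}.

\section{Notation and preliminaries}\label{sec:prelim}

We write $[n]\coloneqq\{1,\dots,n\}$ and $[0]\coloneqq\varnothing$. Throughout, $p$ is an odd prime and $\F$ is an algebraically closed field of characteristic $p$. We identify $\Z_p$ with the prime field of $\F$.

A \emph{type} is a list $\bn=(n_1,k_1,\dots,n_s,k_s;m_1,\dots,m_t)$ of nonnegative integers with $k_i\leq n_i$. It is \emph{$p$-admissible} if $n_i\leq p$ and $2m_j+1\leq p$ for all $i,j$. For $d\in\Z$, let $h_\bn(d)$ be the number of ways to choose a $k_i$-subset of each $[n_i]$ and a subset of each $[m_j]$ so that all the chosen integers add up to $d$. For a finitely supported function $h$ on $\Z$, define
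\[
h^{(p)}:\Z_p\to\mathbb{R},\qquad h^{(p)}(x)\coloneqq\sum_{d\equiv x\ (\mathrm{mod}\ p)}h(d).
\]
The function $r^*$ in Theorem~\ref{thm:main} is then $h_\bn^{(p)}$.

A \emph{module} is a finite-dimensional graded $\F$-vector space $M=\bigoplus_{d\in\Z}M_d$, together with an operator $N$ such that $NM_d\subseteq M_{d+1}$ and $N^p=0$. On tensor products and exterior powers, $N$ acts as a derivation. On the dual $M^*$, whose degrees are negated, it acts as minus the transpose. These are again modules, because the $p$-th power of a derivation is a derivation.

Every module is a direct sum of \emph{strings}, that is, of submodules with a homogeneous basis $v,Nv,\dots,N^{a-1}v$, where $N^av=0$. If $v$ has degree $d$, then the string has \emph{length} $a\leq p$ and \emph{centre} $d+(a-1)/2$. We call it \emph{short} if $a<p$. The lengths and centres that occur are determined by the ranks of the maps $N^j:M_d\to M_{d+j}$. In particular, the strings of a direct summand of $M$ occur among those of $M$. We write $J_a$ for the string occupying the degrees $1,\dots,a$.

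\begin{definition}
A module is \emph{centred at $c$} if each of its short strings has centre $c$.
\end{definition}

\begin{lemma}\label{lem:tensor}
If $M$ is centred at $c$ and $M'$ is centred at $c'$, then $M\otimes M'$ is centred at $c+c'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tensor}]
Up to a shift of degrees, $J_a\otimes J_b$ is $\F[x,y]/(x^a,y^b)$, with $N$ acting as multiplication by $z=x+y$. If $a=p$, then this ring equals $\F[z,y]/(z^p,y^b)$, so it has no short strings.

Next, let $b=2$ and $1\leq a<p$. Since $z^a=ax^{a-1}y\neq0$, the element $1$ generates a string in the degrees $0,\dots,a$. If $a\geq2$, then $w=x-(a-1)y$ satisfies $z^{a-1}w=0$ and $z^{a-2}w=x^{a-1}-x^{a-2}y\neq0$. Hence $w$ generates a string in the degrees $1,\dots,a-1$. The two strings end in different degrees, so they are independent, and they span by a dimension count. Both have centre $a/2$.

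It follows that the lemma holds when $M'$ is a string of length $2$. It also follows that, for $1\leq b<p$, the string $J_b$ is a shifted direct summand of $J_2^{\otimes(b-1)}$ with the same centre. Therefore the lemma holds when $M'$ is any string, and hence in general.
\end{proof}

To model the subset sums of an asymmetric set, we use spinors. Let $V$ be an $\F$-vector space of dimension $2m+1\leq p$ with a nondegenerate symmetric bilinear form. Let $\Cl(V)$ be its Clifford algebra, with relations $vw+wv=\langle v,w\rangle$, and let $\Cl^0(V)$ be the even part. A \emph{spinor space} is a representation $\gamma:\Cl(V)\to\End(S)$ with $\dim S=2^m$. We need three standard facts; see \cite{Che54}.
\begin{enumerate}[label=(S\arabic*)]
\item $\Cl^0(V)$ is a full matrix algebra of dimension $4^m$. Thus $\gamma$ restricts to an isomorphism $\Cl^0(V)\to\End(S)$, and any two spinor spaces are isomorphic as representations of $\Cl^0(V)$.
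\item For each skew-adjoint operator $X$ on $V$, there is a unique linear combination $\widehat X$ of commutators $vw-wv$ such that $\widehat Xv-v\widehat X=Xv$ for all $v\in V$.
\item Antisymmetrization is a linear isomorphism $\bigoplus_{k\text{ even}}\Lambda^kV\to\Cl^0(V)$.
\end{enumerate}
Put $\rho(X)\coloneqq\gamma(\widehat X)$. By (S1), any operator $Y$ on $S$ with $[Y,\gamma(v)]=\gamma(Xv)$ for all $v$ differs from $\rho(X)$ by a scalar.

Suppose that $V$ is the orthogonal sum of $V^0$ and $U\oplus U'$, where $U$ and $U'$ are totally isotropic, and let $(S^0,\gamma^0)$ be a spinor space of $V^0$. Then $S^0\otimes\Lambda U$ is a spinor space of $V$. Here $U$ acts by exterior multiplication, $U'$ acts by contraction, and $v\in V^0$ acts on $S^0\otimes\Lambda^kU$ as $(-1)^k\gamma^0(v)\otimes1$. If $X$ preserves $V^0$, $U$ and $U'$, then comparing commutators with each $\gamma(v)$ gives
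\begin{equation}\label{eq:split}
\rho(X)=\rho^0(X|_{V^0})\otimes1+1\otimes\partial(X|_U)+\text{a scalar},
\end{equation}
where $\partial(X|_U)$ is the derivation of $\Lambda U$ extending $X|_U$.

Let $V_m$ have the basis $w_{-m},\dots,w_m$, with
\[
\deg w_i=i,\qquad \langle w_i,w_j\rangle_0=(-1)^i\delta_{i+j,0},\qquad Nw_i=w_{i+1},\qquad w_{m+1}\coloneqq0.
\]
The operator $N$ is skew-adjoint. Taking $V^0=\F w_0$, and taking $U$ and $U'$ to be spanned by the $w_i$ with $i>0$ and $i<0$ respectively, we obtain a graded spinor space $S_m=\Lambda U$. Each $\gamma(w_i)$ has degree $i$. By the uniqueness in (S2), if $X$ is homogeneous, then $\rho(X)$ is homogeneous of the same degree. We let $N$ act on $S_m$ as $\rho(N)$. Since $[\rho(N)^p,\gamma(v)]=\gamma(N^pv)=0$, the operator $\rho(N)^p$ is a scalar. It has positive degree, so it vanishes. Thus $S_m$ is a module, and its dimension in degree $d$ is the number of subsets of $[m]$ with sum $d$.

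\begin{lemma}\label{lem:centred}
The following hold.
\begin{enumerate}[label=\arabic*)]
\item If $0\leq k\leq n\leq p$, then $\Lambda^kJ_n$ is centred at $k(n+1)/2$.
\item If $2m+1\leq p$, then $S_m$ is centred at some $c\in m(m+1)/4+p\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:centred}]
1) If $k<p$, then $\Lambda^kJ_n$ is a direct summand of $J_n^{\otimes k}$, and Lemma~\ref{lem:tensor} applies. If $k=p$, then it is one-dimensional of the stated degree.

2) By (S1) and (S3), there is a degree-preserving isomorphism
\[
S_m\otimes S_m^*=\End(S_m)\cong\bigoplus_{k\text{ even}}\Lambda^kV_m.
\]
By (S2), it commutes with $N$. As $V_m$ is a string with centre $0$, part 1 shows that $S_m\otimes S_m^*$ is centred at $0$. Let $E$ and $E'$ be short strings of $S_m$, with centres $c$ and $c'$. The dimension of $E\otimes E'^*$ is prime to $p$, so this module contains a short string. Its centre is $c-c'$ by Lemma~\ref{lem:tensor}. Hence $c=c'$.

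To locate $c$, write $e(\theta)\coloneqq e^{2\pi i\theta}$ and evaluate $\sum_d\dim(S_m)_d\,e(d/p)$ in two ways. A string of length $a$ contributes $0$ if $a=p$, and $e(c/p)\sin(\pi a/p)/\sin(\pi/p)$ otherwise. So the sum is a nonnegative multiple of $e(c/p)$. It also equals
\[
\prod_{a=1}^m\bigl(1+e(a/p)\bigr)=e\!\left(\frac{m(m+1)}{4p}\right)\prod_{a=1}^m2\cos\frac{\pi a}{p},
\]
and the last product is positive because $m<p/2$.
\end{proof}

For a $p$-admissible type $\bn$, we now define
\[
M_\bn\coloneqq\bigotimes_{i=1}^s\Lambda^{k_i}J_{n_i}\otimes\bigotimes_{j=1}^tS_{m_j},\qquad
c_\bn\coloneqq\sum_{i=1}^s\frac{k_i(n_i+1)}2+\sum_{j=1}^t\frac{m_j(m_j+1)}4.
\]
The dimension of $M_\bn$ in degree $d$ is $h_\bn(d)$. Let $\|y\|$ denote the distance from $y\in\mathbb{R}$ to $p\Z$.

\begin{lemma}\label{lem:fold}
Let $\bn$ be $p$-admissible. Then $h_\bn^{(p)}(x)$ is a nonincreasing function of $\|x-c_\bn\|$, and for every $b\geq0$,
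\begin{equation}\label{eq:kernel}
T_b\bigl(h_\bn^{(p)}\bigr)=\dim\ker\bigl(N^b|_{M_\bn}\bigr).
\end{equation}
Moreover, $h_\bn$ is unimodal on $\Z$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fold}]
By Lemmas~\ref{lem:tensor} and~\ref{lem:centred}, the module $M_\bn$ is centred at a point of $c_\bn+p\Z$. A string of length $p$ contributes the constant $1$ to $h_\bn^{(p)}$. A short string of length $a$ contributes the indicator function of the $a$-element arc $\{x:\|x-c_\bn\|\leq(a-1)/2\}$. This proves the first assertion. Since these arcs are nested, $T_b(h_\bn^{(p)})$ is the sum of $\min\{a,b\}$ over all the strings, which is $\dim\ker N^b$.

Finally, $h_\bn$ does not depend on $p$, so we may take a prime larger than $\dim M_\bn$. All the strings are then short, and $h_\bn$ is a sum of indicator functions of concentric intervals.
\end{proof}

The last lemma of this section compares different primes.

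\begin{lemma}\label{lem:primes}
If $\bn$ is $p$-admissible and $\ell\geq p$ is prime, then $h_\bn^{(\ell)}\preccurlyeq h_\bn^{(p)}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:primes}]
Write $h=h_\bn$. The total sums agree, so we need only compare $T_b$ for $1\leq b<p$. By Lemma~\ref{lem:fold}, applied to $\ell$, there is an integer $a$ such that
\[
T_b\bigl(h^{(\ell)}\bigr)=\sum_{j\in\Z}\sum_{i=0}^{b-1}h(a+j\ell+i).
\]
Let $\mu$ be a mode of $h$. We may assume that $a\leq\mu<a+\ell$. Put $a'\coloneqq\max\{a,\mu-p\}$, so that $a\leq a'\leq a+\ell-p$ and $a'\leq\mu\leq a'+p$. For $0\leq i<b$, we have
\begin{align*}
\mu\leq a'+jp+i&\leq a+j\ell+i&&\text{if }j\geq1,\\
a+j\ell+i&\leq a'+jp+i\leq\mu&&\text{if }j\leq-1.
\end{align*}
For $j=0$, either $a'=a$ or the second line again holds. Unimodality now gives $h(a+j\ell+i)\leq h(a'+jp+i)$ in every case. Summing, we obtain $T_b(h^{(\ell)})\leq T_b(h^{(p)})$.
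\end{proof}

\section{The compression method and proof of the majorization theorem}\label{sec:compression}

\begin{definition}
An operator $Y$ on a module $M$ \emph{compresses to $N$} if $(Y-N)M_d\subseteq\bigoplus_{e\leq d}M_e$ for every $d$.
\end{definition}

This property is preserved when we add a scalar to $Y$. It also passes to the induced derivations on tensor products and exterior powers. The next lemma plays the part of the monotonicity under compression in \cite{HRY26}. It treats the operator and the target together.

\begin{lemma}\label{lem:monotone}
Suppose that $Y$ compresses to $N$, and let $P\in\F[x]$ be monic of degree $b$. Then $\dim\ker P(Y)\leq\dim\ker N^b$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:monotone}]
The operator $P(Y)-N^b$ raises degrees by less than $b$. Hence, if $P(Y)v=0$, the homogeneous component of $v$ of highest degree lies in $\ker N^b$. By Gaussian elimination, $\ker P(Y)$ has a basis whose highest components are linearly independent.
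\end{proof}

We now show that the models of the fibres of a set can be assembled into an operator that compresses to the model of an initial segment.

\begin{lemma}\label{lem:exterior}
Let $n=\sum_{u\in\Z_p}n_u\leq p$, where $n_u\geq0$, and let $0\leq k\leq n$. There is an operator on $\Lambda^kJ_n$ that compresses to $N$ and is similar to the direct sum of the operators
\[
N+\sum_uuk_u\quad\text{on}\quad\bigotimes_{u\in\Z_p}\Lambda^{k_u}J_{n_u},
\]
taken over all $(k_u)$ with $0\leq k_u\leq n_u$ and $\sum_uk_u=k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exterior}]
Let $X$ be multiplication by $x$ on $V=\F[x]/\bigl(\prod_u(x-u)^{n_u}\bigr)$. If we identify $1,x,\dots,x^{n-1}$ with the basis of $J_n$, then $X$ compresses to $N$. By the Chinese remainder theorem, $X$ is similar to the direct sum of the operators $N+u$ on $J_{n_u}$. The derivation induced by $X$ on $\Lambda^kV$ therefore has both required properties.
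\end{proof}

Write $\Z_p^+\coloneqq\{1,\dots,(p-1)/2\}\subseteq\Z_p$.

\begin{lemma}\label{lem:spin}
Let $m=m_0+\sum_{u\in\Z_p^+}m_u\leq(p-1)/2$, where all the terms are nonnegative integers. There is an operator on $S_m$ that compresses to $N$ and is similar to the direct sum of the operators
\[
N+\sum_uuk_u\quad\text{on}\quad S_{m_0}\otimes\bigotimes_{u\in\Z_p^+}\Lambda^{k_u}J_{m_u},
\]
taken over all $(k_u)$ with $0\leq k_u\leq m_u$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spin}]
Let $Q\coloneqq x^{2m_0+1}\prod_u(x^2-u^2)^{m_u}$ and $V\coloneqq\F[x]/(Q)$, and let $X$ be multiplication by $x$. For $f\in V$, let $\lambda(f)$ be the coefficient of $x^{2m}$ in the representative of $f$ of degree at most $2m$. Since $Q$ is odd, the substitution $x\mapsto-x$ acts on $V$ and preserves $\lambda$. Hence
\[
\langle f,g\rangle\coloneqq(-1)^m\lambda\bigl(f(x)g(-x)\bigr)
\]
is a symmetric form for which $X$ is skew-adjoint.

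We first compress $X$. Identify $x^i$ with $w_{i-m}\in V_m$. Then $X$ compresses to $N$, and $\langle x^i,x^j\rangle=\langle x^i,x^j\rangle_0$ whenever $i+j\leq2m$. Thus $\langle f,g\rangle=\langle f,Tg\rangle_0$, where $T$ is self-adjoint for $\langle\cdot,\cdot\rangle_0$ and $T-1$ strictly lowers degrees. In particular, the form $\langle\cdot,\cdot\rangle$ is nondegenerate. Since $p$ is odd, the binomial series in $T-1$ gives a self-adjoint square root $R$ of $T$, and $R-1$ strictly lowers degrees. So $R:V\to V_m$ is an isometry, and $RXR^{-1}=N+Z$, where $Z$ does not raise degrees. The operator $Z$ is skew-adjoint, and so are its homogeneous components. Therefore
\[
Y\coloneqq\rho(RXR^{-1})=N+\rho(Z)
\]
compresses to $N$ on $S_m$.

We next decompose $Y$. Let $V^a$ be the generalized eigenspace of $X$ for the eigenvalue $a$. Skew-adjointness shows that $V^a\perp V^{a'}$ unless $a+a'=0$. Hence $V$ is the orthogonal sum of $V^0$ and $U\oplus U'$, where
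\[
U=\bigoplus_{u\in\Z_p^+}V^u\qquad\text{and}\qquad U'=\bigoplus_{u\in\Z_p^+}V^{-u}
\]
are totally isotropic. The restriction of $X$ to $V^u$ is similar to $N+u$ on $J_{m_u}$.

We claim that there is an isometry $V^0\to V_{m_0}$ taking $X$ to $N$. Choose a cyclic vector $v$ of $V^0$. The functional $f\mapsto\langle f(X)v,v\rangle$ on $\F[x]/(x^{2m_0+1})$ vanishes on odd powers of $x$. So it is the coefficient of $x^{2m_0}$ in $(-1)^{m_0}\varphi f$ for some even polynomial $\varphi$. Nondegeneracy gives $\varphi(0)\neq0$. Hence $\varphi\equiv\psi^2\pmod{x^{2m_0+1}}$ for an even polynomial $\psi$, and $f(X)v\mapsto\psi(N)f(N)w_{-m_0}$ is the required isometry.

By (S1) and \eqref{eq:split}, after subtracting a scalar from $Y$ we obtain an operator similar to $N\otimes1+1\otimes\partial(X|_U)$ on $S_{m_0}\otimes\Lambda U$. Writing $\Lambda U$ as the direct sum of the spaces $\bigotimes_u\Lambda^{k_u}V^u$ gives the stated decomposition.
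\end{proof}

We can now prove the majorization theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bn$ be the type of the given sets, so that $r^*=h_\bn^{(p)}$. We use induction on $|G|$, for all eligible primes $p$ at once. If $G$ is trivial, then both $r$ and $r^*$ take the value $1$ at a single point and vanish elsewhere. Suppose that $G$ is nontrivial. By Lemma~\ref{lem:primes}, we may assume that $p$ is the least prime factor of $|G|$. Choose a surjective homomorphism $\pi:G\to\Z_p$, and let $H$ be its kernel.

Replacing an element $d$ of $D_j$ by $-d$ preserves asymmetry and translates $r_{D_j}$ by $-d$. We may therefore assume that $\pi(D_j)\subseteq\{0\}\cup\Z_p^+$ for every $j$. Define the fibres
\[
A_{i,u}\coloneqq A_i\cap\pi^{-1}(u),\qquad D_{j,u}\coloneqq D_j\cap\pi^{-1}(u),\qquad b_u\coloneqq|B\cap\pi^{-1}(u)|.
\]
Consider a choice of subsets counted by $r$. Its \emph{profile} $\kappa$ records the number $k_{i,u}$ of elements chosen from $A_{i,u}$ for each $u\in\Z_p$, and the number $k'_{j,u}$ chosen from $D_{j,u}$ for each $u\in\Z_p^+$. Then $r=\sum_\kappa r_\kappa$, where $r_\kappa$ is the convolution of all the functions
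\[
r_{A_{i,u},k_{i,u}}\quad(u\in\Z_p),\qquad r_{D_{j,u},k'_{j,u}}\quad(u\in\Z_p^+),\qquad r_{D_{j,0}}.
\]
Let $\bn(\kappa)$ be the type of this convolution, which is $p$-admissible. The function $r_\kappa$ is supported on the coset $\pi^{-1}(\sigma(\kappa))$, where
\[
\sigma(\kappa)\coloneqq\sum_{i,u}uk_{i,u}+\sum_{j,u}uk'_{j,u}\in\Z_p.
\]

Each $D_{j,0}$ is an asymmetric subset of $H$. Every other fibre can be translated into $H$, and this only translates $r_\kappa$, since a fixed number of its elements is chosen. The induction hypothesis for $H$ and \eqref{eq:kernel} therefore give
\begin{equation}\label{eq:fibre}
\sum_{x\in B}r_\kappa(x)\leq T_{b_{\sigma(\kappa)}}\bigl(h^{(p)}_{\bn(\kappa)}\bigr)=\dim\ker\bigl(N^{b_{\sigma(\kappa)}}|_{M_{\bn(\kappa)}}\bigr).
\end{equation}

Apply Lemma~\ref{lem:exterior} to the fibre sizes of each $A_i$, and Lemma~\ref{lem:spin} to those of each $D_j$. The resulting operators induce a derivation $Y$ on the tensor product $M_\bn$. It compresses to $N$, and it is similar to the direct sum over $\kappa$ of the operators $N+\sigma(\kappa)$ on $M_{\bn(\kappa)}$. Let
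\[
P(x)\coloneqq\prod_{u\in\Z_p}(x-u)^{b_u},
\]
which is monic of degree $|B|$. On the summand indexed by $\kappa$, each factor $Y-u$ with $u\neq\sigma(\kappa)$ is invertible. Hence $\dim\ker P(Y)$ is the sum over $\kappa$ of the right-hand sides of \eqref{eq:fibre}. By Lemma~\ref{lem:monotone} and \eqref{eq:kernel},
\[
\sum_{x\in B}r(x)\leq\dim\ker P(Y)\leq\dim\ker\bigl(N^{|B|}|_{M_\bn}\bigr)=T_{|B|}(r^*).
\]
This is \eqref{eq:main}. Both $r$ and $r^*$ have total sum $\prod_i\binom{n_i}{k_i}\prod_j2^{m_j}$, so $r\preccurlyeq r^*$.
\end{proof}

\section{Applications of the majorization theorem}\label{sec:app}

\subsection{Subset sums}
To pass from asymmetric sets to arbitrary sets, we split the set into two asymmetric halves.

\begin{proof}[Proof of Theorem~\ref{thm:EM}]
Part 3 is a special case of Theorem~\ref{thm:main}. So is the assertion about $r_{A,k}$ in part 1, because $C_n$ is a translate of $\IS_n$.

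For part 2, note that $|G|$ is odd, so no element of $A$ is its own negative. Thus $A$ consists of pairs $\{a,-a\}$ and of unpaired elements. Put one member of each pair into $D_1$ and the other into $D_2$, and divide the unpaired elements as evenly as possible. We obtain a partition of $A$ into asymmetric sets of sizes $m_1=\lceil n/2\rceil$ and $m_2=\lfloor n/2\rfloor$, both at most $(p-1)/2$. Theorem~\ref{thm:main} gives
\[
r_A=r_{D_1}*r_{D_2}\preccurlyeq r_{\IS_{m_1}}*r_{\IS_{m_2}}.
\]
The right-hand side is a translate of $r_{\IS_{m_1}}*r_{-\IS_{m_2}}=r_{C_{n+1}\setminus\{0\}}$.

It remains to bound $r_A$ in part 1. Choose $a\in A$, taking $a=0$ if $0\in A$, and put $A'\coloneqq A\setminus\{a\}$. Then $r_A(x)=r_{A'}(x)+r_{A'}(x-a)$. By part 2, which is trivially valid for the empty set,
\[
T_b(r_A)\leq2T_b(r_{A'})\leq2T_b\bigl(r_{C_n\setminus\{0\}}\bigr)=T_b(r_{C_n})
\]
for every $b$. Both total sums equal $2^n$.
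\end{proof}

\subsection{Convexity and Pollard-type inequalities}
As in \cite{HRY26}, Karamata's inequality converts majorization into a statement about popular sums.

\begin{thm}\label{thm:pollard}
In the setting of Theorem~\ref{thm:main}, every convex function $\Phi:[0,\infty)\to\mathbb{R}$ with $\Phi(0)=0$ satisfies
\[
\sum_{x\in G}\Phi(r(x))\leq\sum_{x\in\Z_p}\Phi(r^*(x)).
\]
In particular, for every positive integer $L$,
\begin{equation}\label{eq:pollard}
\sum_{\tau=1}^L|\{x\in G:r(x)\geq\tau\}|\geq\sum_{\tau=1}^L|\{x\in\Z_p:r^*(x)\geq\tau\}|.
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:pollard}]
The first inequality follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:karamata}. For the second, take $\Phi(y)=-\min\{y,L\}$.
\end{proof}

The support of $h_\bn$ is an interval of $1+\sum_ik_i(n_i-k_i)+\sum_jm_j(m_j+1)/2$ integers. Hence the case $L=1$ of \eqref{eq:pollard} reads
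\[
|\operatorname{supp}r|\geq\min\Bigl\{p,\ 1+\sum_{i=1}^sk_i(n_i-k_i)+\sum_{j=1}^t\frac{m_j(m_j+1)}2\Bigr\}.
\]
For odd $p$, this contains the Cauchy--Davenport theorem and the theorems of Dias da Silva--Hamidoune and Balandraud.

\subsection{Monotonicity of representation functions for intervals}
The next result tells us where the extremal functions take their largest values. Let $s_n$ be the sum of the integers in $C_n$. Thus $s_n=0$ for odd $n$, and $s_n=n/2$ for even $n$.

\begin{prop}\label{prop:monotone}
Let $1\leq n\leq p$ and $0\leq k\leq n$. On $\Z_p$, the value $r_{\IS_n,k}(x)$ is a nonincreasing function of $\|x-k(n+1)/2\|$, and $r_{C_n}(x)$ is a nonincreasing function of $\|x-s_n/2\|$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:monotone}]
The first statement is a case of Lemma~\ref{lem:fold}. For the second, let $\bn$ be the type with $s=0$, $m_1=\lceil(n-1)/2\rceil$ and $m_2=\lfloor(n-1)/2\rfloor$. Then
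\begin{equation}\label{eq:Cn}
r_{C_n}(x)=2h_\bn^{(p)}\bigl(x+m_2(m_2+1)/2\bigr).
\end{equation}
Since $c_\bn-m_2(m_2+1)/2=s_n/2$, Lemma~\ref{lem:fold} applies again.
\end{proof}

\section{Extremal values of \texorpdfstring{$r_A$ and $r_{A,k}$ in $\Z_p$}{the representation functions}}\label{sec:extremal}

We finish with the exact solution of the Erd\H{o}s--Moser problem in $\Z_p$ and of the corresponding minimization problem.

\begin{thm}\label{thm:values}
Let $p$ be an odd prime, let $1\leq n\leq p$, and let $0\leq k\leq n$. For every $n$-element set $A\subseteq\Z_p$ and every $x\in\Z_p$,
\begin{align*}
r_{C_n}\!\left(\left\lfloor\tfrac{s_n+p}2\right\rfloor\right)&\leq r_A(x)\leq r_{C_n}\!\left(\left\lfloor\tfrac{s_n}2\right\rfloor\right),\\
r_{\IS_n,k}\!\left(\left\lfloor\tfrac{k(n+1)+p}2\right\rfloor\right)&\leq r_{A,k}(x)\leq r_{\IS_n,k}\!\left(\left\lfloor\tfrac{k(n+1)}2\right\rfloor\right).
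\end{align*}
All four bounds are attained.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
Suppose that $f\preccurlyeq g$ are functions on $\Z_p$. Comparing $T_1$ gives $\max f\leq\max g$, and comparing $T_{p-1}$ gives $\min f\geq\min g$. Apply this to Theorem~\ref{thm:EM}, and locate the extreme values of $g$ by Proposition~\ref{prop:monotone}. The bounds are attained by $A=C_n$ and $A=\IS_n$, respectively.
\end{proof}

As a consequence, the extremal values over the integers bound the discrepancy modulo every odd prime. Let $E_n$ be the largest number of subsets of $C_n\subseteq\Z$ with a common sum, and let $E_{n,k}$ be the largest number of $k$-subsets of $[n]$ with a common sum.

\begin{cor}\label{cor:discrepancy}
Under the hypotheses of Theorem~\ref{thm:values},
\[
\Bigl|r_A(x)-\frac{2^n}p\Bigr|\leq E_n\qquad\text{and}\qquad\Bigl|r_{A,k}(x)-\frac1p\binom nk\Bigr|\leq E_{n,k}.
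\]
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:discrepancy}]
By Theorem~\ref{thm:values}, it is enough to treat $r_{C_n}$ and $r_{\IS_n,k}$. By Lemma~\ref{lem:fold} and \eqref{eq:Cn}, each has the form $h^{(p)}$ for a unimodal integer-valued function $h$, whose maximum is $E_n$ or $E_{n,k}$ respectively. Such an $h$ is a sum of $\max h$ indicator functions of intervals. An interval of $a$ integers meets each residue class modulo $p$ in a number of points that differs from $a/p$ by less than $1$.
\end{proof}

\begin{remark}
We have not classified the extremal sets, and they need not be progressions. For example, for large $p$ the asymmetric sets $\{1,2,3\}$ and $\{1,3,4\}$ have the same multiset of representation numbers. In groups other than $\Z_p$, our method requires the size restrictions of Theorem~\ref{thm:main}, which ensure that $N^p=0$. We leave open the problem for larger sets in such groups.
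\end{remark}

\end{document}
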